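\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amsthm,amssymb,enumerate}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\BX}{\mathbf{X}}
\newcommand{\BY}{\mathbf{Y}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ham}{ham}
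\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\OPT}{OPT}

\title{\bf $O(\sqrt{\log n})$-Approximation Algorithms for Bipartiteness Ratio and Sparsest Cut in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an $O(\sqrt{\log n})$-approximation algorithm for the bipartiteness ratio of an undirected graph with $n$ vertices and $m$ edges. For polynomially bounded weights, it makes $O(\log^2 n\log\log n)$ single-commodity flow computations and runs in $\wt O(m)$ time. This improves the $O(\log n)$-approximation of Soma, Ye, and Yoshida. The same guarantees hold for sparsest cut and, as a pseudo-approximation, for balanced separator. For these problems, the ratio $O(\sqrt{\log n})$ previously required $n^{\eps}$ flow computations for a constant $\eps>0$.

The main tool is a random walk with $d$ bits of memory. It merges $d$ single-commodity flows into one multicommodity flow of congestion $\sqrt d$, and it replaces the chaining argument of Arora, Rao, and Vazirani.

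As an application, we obtain an $\wt O(m)$-time $O(\sqrt{\log n})$-approximation for minimum uncut. Finally, we approximate the directed bipartiteness ratio within a factor of $2+\eps$ in nearly linear time.
\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices and $m$ edges, whose edge weights $w$ and vertex weights $b$ are positive integers. The \emph{$b$-bipartiteness ratio} of $G$ is
\[
 \beta_b(G):=\min_{x\in\{0,\pm1\}^V\setminus\{0\}}\beta_b(x),
 \qquad\text{where}\quad
 \beta_b(x):=\frac{\sum_{ij\in E}w_{ij}\,|x_i+x_j|}{\sum_{i\in V}b_i\,|x_i|}.
\]
It is small when some part of $G$ is nearly bipartite and loosely attached to the rest. Trevisan~\cite{Tre12} introduced the case $b=\deg$, related it to the largest eigenvalue of the normalized Laplacian, and used it to approximate maximum cut. Its counterpart at the other end of the spectrum is the \emph{sparsest cut} value
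\[
 \Phi_b(G):=\min_{\emptyset\ne S\subsetneq V}\frac{w(E(S,\ol S))}{\min\{b(S),b(\ol S)\}}.
\]

Soma, Ye, and Yoshida~\cite{SYY25} approximated $\beta_b(G)$ within $O(\log n)$ using polylogarithmically many maximum flows. This matches what is known for sparsest cut with so few flows. For sparsest cut, semidefinite programming (SDP) gives the ratio $O(\sqrt{\log n})$~\cite{ARV09}, and Sherman~\cite{She09} obtained the ratio $O(\sqrt{(\log n)/\eps})$ from $\wt O(n^\eps)$ flows. His tradeoff has remained the best known~\cite{HMR26}. We show that neither problem needs such a tradeoff.

\subsection{Our Contributions}

Write $W:=w(E)\cdot b(V)$. We assume that $m=\Omega(n)$ and that the weights have $\poly(n)$ bits. The notation $\wt O$ hides powers of $\log(nW)$. As in~\cite{SYY25}, we count arithmetic operations on real numbers. Running times are in expectation, and ``with high probability'' means with probability $1-1/\poly(n)$.

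\begin{theorem}\label{thm:main}
There is a randomized algorithm that, with high probability, finds a nonzero $x\in\{0,\pm1\}^V$ with
\[
 \beta_b(x)\le O(\sqrt{\log n})\cdot\beta_b(G).
\]
It uses $O(\log n\cdot\log b(V)\cdot\log\log W)$ single-commodity max-flow computations on undirected graphs of size $O(m)$, and $\wt O(m)$ further operations. If $W\le\poly(n)$, it can be implemented in $\wt O(m)$ total time.
\end{theorem}

For comparison, the $O(\log n)$-approximation of~\cite{SYY25} uses $O(\log^2 n\log W)$ flows. Our proof covers sparsest cut at the same time. Call $S$ \emph{$\kappa$-balanced} if $\min\{b(S),b(\ol S)\}\ge\kappa\, b(V)$.

\begin{theorem}\label{thm:sparsest}
Within the bounds of Theorem~\ref{thm:main}, one can find with high probability an $O(\sqrt{\log n})$-approximate cut for $\Phi_b(G)$. For fixed $\kappa>0$, one can likewise find an $\Omega(\kappa)$-balanced cut whose weight is $O(\sqrt{\log n})$ times the minimum weight of a $\kappa$-balanced cut.
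\end{theorem}

\begin{table}[t]
\centering
\caption{Earlier algorithms and this work, for polynomially bounded weights. Here $\eta$ is the optimal uncut fraction.}\label{tab:results}
\begin{tabular}{llll}
Problem & Reference & Ratio & Complexity\\ \hline\hline
Bipartiteness ratio & \cite{SYY25} & $O(\log n)$ & $\wt O(1)$ max-flows\\
 & \bf Theorem~\ref{thm:main} & $O(\sqrt{\log n})$ & $\wt O(m)$\\ \hline
Sparsest cut & \cite{OSVV08,AK16} & $O(\log n)$ & $\wt O(1)$ max-flows\\
 & \cite{She09,HMR26} & $O(\sqrt{(\log n)/\eps})$ & $\wt O(m+n^{1+\eps})$\\
 & \bf Theorem~\ref{thm:sparsest} & $O(\sqrt{\log n})$ & $\wt O(m)$\\ \hline
Minimum uncut & \cite{ACMM05} & $O(\sqrt{\log n})$ & SDP\\
 & \cite{SYY25} & $O(\log n\log(1/\eta))$ & $\wt O(mn)$\\
 & \bf Theorem~\ref{thm:uncut} & $O(\sqrt{\log n})$ & $\wt O(m)$\\ \hline
Directed bipartiteness ratio & \cite{SYY25} & $O(\log n)$ & Linear programming\\
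 & \bf Theorem~\ref{thm:directed} & $2+\eps$ & $\wt O(m)$\\ \hline
\end{tabular}
\end{table}

\subsection{Application to Min Uncut}

The \emph{minimum uncut} problem asks for a bipartition of $V$ minimizing the weight of the edges inside the two sides. When the optimum is an $\eta$ fraction of $w(E)$, the algorithm of~\cite{SYY25} has ratio $O(\log n\log(1/\eta))$ and takes $\wt O(mn)$ time. We match the ratio of the SDP algorithm of Agarwal, Charikar, Makarychev, and Makarychev~\cite{ACMM05} in nearly linear time.

\begin{theorem}\label{thm:uncut}
For polynomially bounded weights, there is an $\wt O(m)$-time algorithm that finds an $O(\sqrt{\log n})$-approximation for minimum uncut with high probability.
\end{theorem}

Our reduction to the $b$-bipartiteness ratio loses only a constant factor. Hence any polynomial-time improvement of the ratio in Theorem~\ref{thm:main} to $o(\sqrt{\log n})$ would also improve on~\cite{ACMM05}.

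\subsection{Directed Bipartiteness Ratio}

For a directed graph, \cite{SYY25} defines $\beta_b$ by replacing the term $|x_i+x_j|$ of each arc $(i,j)$ with
\[
 \psi_{ij}(x):=\begin{cases}|x_i+x_j|&\text{if }x_i\ge x_j,\\ |x_i|+|x_j|&\text{otherwise.}\end{cases}
\]
That paper gives a polynomial-time $O(\log n)$-approximation and asks for an approximation in $\wt O(m)$ time. A short separate argument gives one with a constant ratio. Table~\ref{tab:results} collects our results.

\begin{theorem}\label{thm:directed}
For fixed $\eps>0$ and polynomially bounded weights, the directed $b$-bipartiteness ratio has a randomized $\wt O(m)$-time $(2+\eps)$-approximation algorithm.
\end{theorem}

\subsection{Our Technique}

\subsubsection*{Merging flows}
Like~\cite{AK16,SYY25}, we use matrix multiplicative weight update (MMWU). Each round embeds the vertices as vectors, and we must either find a sparse cut or route demands between distant vectors. The congestion of the routing determines the approximation ratio.

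The angles between the vectors are captured by $d=O(\log n)$ random hyperplane cuts. Suppose that we can route flows $f^1,\dots,f^d$ across these cuts, each with congestion one. Their sum may have congestion $d$. With random signs $g_a$, however, the flow $\sum_a g_af^a$ has expected congestion at most $\sqrt d$ on each edge.

We let a particle carry $g$ as its memory and follow this flow. From time to time it overwrites a bit $g_a$ with the side of cut $a$ on which it stands. The two kinds of moves balance exactly, so the memory stays uniform and independent of the position. A particle that stayed on one side of cut $a$ would learn that side, contradicting this independence. Thus it crosses each cut with constant probability.

\subsubsection*{Fast implementation}
A particle may take many steps, so we cannot simulate one from every vertex. However, when flow paths are long, the vertex weights can be gathered at a few random hubs, and then a few particles suffice. We partition the graph into parts in which the path length times the number of hubs is $\wt O(n)$. A sequence of nested cuts reduces vectors of arbitrary lengths to unit vectors.

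\subsubsection*{Application to min uncut}
We repeatedly fix the sides of a constant fraction of the remaining vertex weight, as in~\cite{ACMM05}. There the weights come from an SDP solution. We learn suitable weights by multiplicative updates.

\subsection{Related work}

The cut-matching game is due to Khandekar, Rao, and Vazirani~\cite{KRV09}. The ratio $O(\log n)$ with polylogarithmically many flows was reached in~\cite{OSVV08,AK16}, and the ratio $O(\sqrt{\log n})$ in $\wt O(n^2)$ time in~\cite{AHK10}. Sherman's algorithm chains together paths from different flows. It was simplified by Kolmogorov~\cite{Kol23}, and extended to directed graphs~\cite{LTW24}, vertex separators~\cite{KS26}, and vertex-weighted oracles with balance guarantees~\cite{HMR26}. All of these keep the factor $n^\eps$. Sherman also proved an $\Omega(\log n/\log\log n)$ barrier for cut-matching algorithms that do not reroute flow. Our walk does reroute, since it lets flows cancel before extracting paths.

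The auxiliary graph that we use for the bipartiteness ratio comes from~\cite{ACMM05,SYY25}. It expresses $\beta_b$ as a sparsest cut with general demands, so the ratio $O(\sqrt{\log n})$ in polynomial time already follows from the SDP rounding of Chang, Naor, and Ren~\cite{CNR25}. The point of Theorem~\ref{thm:main} is to reach this ratio in nearly linear time. Our walk is inspired by lifted Markov chains~\cite{DHN00} and the zig-zag sampler~\cite{BFR19}, which also attach signs to a state while preserving a product measure.

\section{Preliminaries}

\paragraph{Notation.}
For edge capacities $c$ and $z\in\R^V$, let $c[z]:=\sum_{pq\in E}c_{pq}|z_p-z_q|$. Thus $c[\one_S]$ is the capacity of the cut $S$. We write $\norm z_b^2:=\sum_pb_pz_p^2$. A \emph{demand matrix} is a nonnegative matrix $D\in\R^{V\times V}$. For $z\in\R^V$, and for vectors or scalars $v=(v_p)_{p\in V}$, let
\[
 D[z]:=\sum_{p,q}D_{pq}|z_p-z_q|,\qquad \cE_D(v):=\sum_{p,q}D_{pq}\norm{v_p-v_q}^2 .
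\]

\begin{definition}
A demand matrix $D$ is \emph{$b$-bounded} if row $p$ and column $p$ each sum to at most $b_p$, for every $p$. It is \emph{succinct} if it is stored so that $D$ and $D^\top$ can be applied to a vector in $\wt O(m)$ time. A random demand matrix has \emph{congestion $K$} if $\E D[z]\le K\,c[z]$ for every fixed $z\in\R^V$.
\end{definition}

By the triangle inequality, demands routed along paths with expected load at most $Kc_e$ on each edge $e$ have congestion $K$.

\subsection{Flows and Fair Cuts}

A flow is an antisymmetric function $f(p,q)$ on the edges. Let $\dv f(p):=\sum_qf(p,q)$, $\val(f):=\frac12\sum_p|\dv f(p)|$, and $\norm f_1:=\sum_e|f(e)|$. With dynamic trees~\cite{ST83}, in $O(m\log n)$ time one can cancel the cycles of a flow and decompose the rest into $O(m)$ simple paths, each from a vertex of positive divergence to one of negative divergence. The procedure reports the endpoints, value, and length of each path. It can also add up the paths below a given length.

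We turn a graph into a network by joining some vertices to a source and others to a sink. The capacities of these new edges are called \emph{supplies} and \emph{sink capacities}.

\begin{definition}[\cite{LNPS23}]
A source--sink cut and a feasible source--sink flow form an \emph{$\alpha$-fair pair} if every edge of the cut carries at least $1/\alpha$ of its capacity from the source side to the sink side.
\end{definition}

The cut of a fair pair has capacity at most $\alpha$ times the flow value. No flow cycle crosses it, so we take the flow to be acyclic. We specify the cut by the set $X$ of original vertices on its source side. A minimum cut and a maximum flow are $1$-fair, so one max-flow computation gives a fair pair. There is also a faster way.

\begin{theorem}[{\cite{LNPS23}; see also \cite[Theorem~A.2]{ADK25}}]\label{thm:fair}
In an undirected network whose positive capacities have ratio $\poly(n)$, a $(1+\zeta)$-fair pair can be found with high probability in $\wt O(m/\zeta^3)$ time, for any $\zeta\in(0,1]$.
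\end{theorem}

Fairness can be checked in linear time, so we repeat this algorithm until it succeeds.

\subsection{Matrix Multiplicative Weight Update}

\begin{lemma}[{\cite[Theorem~10]{Kal07}, with step size $1/2$}]\label{lem:mmwu}
Let $0\preceq\BF_t\preceq\mathbf I$, for $t\in[T]$, be operators on a Euclidean space of dimension at most $n$. Let $\BX_t$ be $\exp(-\frac12\sum_{t'<t}\BF_{t'})$ divided by its trace. Then
\[
 \sum_t\tr(\BF_t\BX_t)\le2\lambda_{\min}\Bigl(\sum_t\BF_t\Bigr)+4\ln n .
\]
\end{lemma}

\section{Routing Across Many Cuts at Once}\label{sec:routing}

In this section, $G=(V,E)$ has capacities $c$ and vertex masses $\mu\ge0$. We are given $d=O(\log n)$ cuts, written as $s^1,\dots,s^d\in\{\pm1\}^V$, and a constant $\eps\in(0,1/2]$.

\subsection{Merging Flows by a Walk with Memory}

\begin{lemma}[Flow merging]\label{lem:merge}
Suppose that $\mu(V)>0$. Let $f^1,\dots,f^d$ be flows with $|f^a(e)|\le c_e$ and $0\le s^a_p\dv f^a(p)\le\mu_p$ for all $a,e,p$. Then there is a random pair $(P,Q)$ of vertices, each with distribution $\mu/\mu(V)$, such that
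\begin{enumerate}[(1)]
\item $\mu(V)\,\E|z_P-z_Q|\le\sqrt d\;c[z]$ for every $z\in\R^V$;
\item $\mu(V)\Pr(s^a_P\ne s^a_Q)\ge\val(f^a)/3$ for every $a\in[d]$.
\end{enumerate}
After $O(md)$ preprocessing time, a sample takes expected time $\wt O\bigl(1+\sum_a\norm{f^a}_1/\mu(V)\bigr)$.
\end{lemma}

\begin{proof}
Write $\sigma^a:=\dv f^a$, and $f_g:=\sum_ag_af^a$ for $g\in\{\pm1\}^d$. Define a weighted digraph whose nodes are a root and the states $(p,g)\in V\times\{\pm1\}^d$. It has three kinds of arcs:
\begin{itemize}
\item a \emph{move} from $(p,g)$ to $(q,g)$, of weight $f_g(p,q)_+$;
\item a \emph{flip} from $(p,g)$ to the state with bit $g_a$ negated, of weight $(-g_a\sigma^a_p)_+$;
\item arcs from the root to $(p,g)$ and back, each of weight $\mu_p$.
\end{itemize}
At a state $(p,g)$, the outgoing weight minus the incoming weight is
\[
 \dv f_g(p)+\sum_a\bigl((-g_a\sigma^a_p)_+-(g_a\sigma^a_p)_+\bigr)
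 =\sum_ag_a\sigma^a_p-\sum_ag_a\sigma^a_p=0 .
\]
Thus the digraph is Eulerian. Run a random walk from the root, choosing arcs in proportion to their weights, until it returns. Let $(P,g)$ and $(Q,g')$ be its first and last states.

The component of the root is strongly connected, and the weighted out-degrees form a stationary measure on it. The expected number of visits to a node during an excursion is its stationary measure divided by that of the root. Hence each arc of this component is traversed
\begin{equation}\label{eq:excursion}
 \frac{\text{weight of the arc}}{2^d\mu(V)}
\end{equation}
times in expectation. In particular, both $(P,g)$ and $(Q,g')$ have the product distribution of $\mu/\mu(V)$ and uniform signs.

By~\eqref{eq:excursion}, $\mu(V)$ times the expected number of moves along an edge $e$ is at most
\[
 2^{-d}\sum_g|f_g(e)|\le\Bigl(\sum_af^a(e)^2\Bigr)^{1/2}\le\sqrt d\,c_e .
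\]
This proves (1).

For (2), fix $a$ and let $\Delta:=\Pr(s^a_P\ne s^a_Q)$. A flip of bit $a$ at a vertex $p$ sets that bit to $s^a_p$. Let $N_+$ and $N_-$ count the flips that set it to $s^a_P$ and to $-s^a_P$, respectively. A flip of positive weight has $\mu_p>0$, so it lies in the component of the root. Therefore \eqref{eq:excursion} gives
\[
 \E[N_++N_-]=\frac{\sum_p|\sigma^a_p|}{2\mu(V)}=\frac{\val(f^a)}{\mu(V)} .
\]
The two types of flips alternate, so $N_+-N_-=\one[g'_a=s^a_P]-\one[g_a=s^a_P]$. By the product distributions of the first and last states,
\[
 \E[N_+-N_-]\le\Pr(g'_a=s^a_Q)+\Delta-\tfrac12=\Delta .
\]
Finally, $|\sigma^a_p|\le\mu_p$, so at every step the walk is at least as likely to return to the root as to flip bit $a$. Summing over the steps taken from vertices $p$ with $s^a_p\ne s^a_P$ gives $\E N_-\le\Delta$. Hence $\E[N_++N_-]\le3\Delta$, which proves (2).

To make each step fast, first replace every vertex $p$ by a balanced binary tree whose leaves hold the edges at $p$. The top of the tree keeps the mass $\mu_p$, and its other nodes have mass zero. Extend each $f^a$ through the tree so that its divergence sits at the top. This multiplies $\norm{f^a}_1$ by $O(\log m)$. The proof of (1) only counts moves along original edges, so both conclusions still hold. All degrees are now at most three, and a step takes $O(d)$ time. By~\eqref{eq:excursion}, the expected number of steps is $O(1+\sum_a\norm{f^a}_1/\mu(V))$ for the extended flows.
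\end{proof}

\subsection{Few Hubs or Short Paths}

A \emph{packing} is a weighted family of simple paths in which the paths using an edge $e$ have total weight at most $c_e$, and the paths starting at a vertex $p$ have total weight at most $\mu_p$. For $R\subseteq V$, let $\lambda(R,h)$ be the largest weight of a packing in $G[R]$ whose paths all have at least $h$ vertices. Put $\ell:=\lceil\log_2(1+\log_2n)\rceil$ and $J:=2^\ell$.

\begin{lemma}\label{lem:hubs}
Using $O(\ell^2)$ fair pairs and $\wt O(m)$ further time, one can compute a random partition $R_0,\dots,R_{J-1}$ of $V$, hub sets $U_0,\dots,U_{J-1}\subseteq V$, and a demand matrix $\Gamma$ with $\wt O(m)$ nonzero entries, such that
\begin{enumerate}[(1)]
\item the edges between different parts have total capacity at most $\mu(V)$;
\item for $p\in R_j$, row $p$ of $\Gamma$ is supported on $U_j$ and sums to $\mu_p$;
\item $\Gamma[z]\le O(\ell^4)\,c[z]$ for all $z\in\R^V$;
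\item $\E|U_j|=O(\ell n/2^j)$ for all $j$;
\item $\E\sum_j\lambda(R_j,2^{j+1})\le\eps\mu(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k:=\lceil4\ell/\eps\rceil$ and $C:=2k\ell$. Consider the complete binary tree with leaves $0,\dots,J-1$. Label each internal node by the first leaf of its right subtree. Each $j\in\{1,\dots,J-1\}$ labels exactly one node, and leaf $j-1$ is in the left subtree of that node. We pass $V$ down from the root and let $R_j$ be the set that reaches leaf $j$.

Suppose that the node labelled $j$ receives $R$. Independently for $i\in[k]$, sample $Y_i\subseteq R$ by keeping each vertex with probability $2^{-j}$. Compute a $2$-fair pair in $G[R]$ with capacities $Cc$ and supplies $\mu$, with $Y_i$ merged into the sink. Its source side $X_i\subseteq R\setminus Y_i$ satisfies
\begin{equation}\label{eq:hubcut}
 c(E(X_i,R\setminus X_i))\le2\mu(R)/C .
\end{equation}
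Pass $R^-:=\bigcap_iX_i$ to the left child and $R\setminus R^-$ to the right child. Set $U_j:=\bigcup_iY_i$, and set $U_0:=V$. This gives (4). The sets at one depth are disjoint, so their networks can be solved together, and $k\ell$ fair pairs suffice. By~\eqref{eq:hubcut}, the separated edges have total capacity at most $\ell k\cdot2\mu(V)/C=\mu(V)$. This gives (1).

If $p\in R_j\cap U_j$, set $\Gamma_{pp}:=\mu_p$. Any other $p\in R_j$ lies outside some $X_i$ of the node labelled $j$. By fairness, the $i$th flow sends at least $\mu_p/2$ from $p$ to $Y_i$. Rescale these paths to total value $\mu_p$, and let their endpoints define row $p$ of $\Gamma$. All these paths together put load at most $2k\ell C\,c_e$ on each edge $e$. This gives (2) and (3).

For (5), condition on the sets received at the depth of the node labelled $j$. Let $(Y,X)$ be one more independent copy of $(Y_i,X_i)$, used only in the analysis. Take a packing that attains $\lambda(R^-,2^j)$, chosen independently of $(Y,X)$. Each of its paths meets $Y$ with probability at least $1-1/e>1/2$. A path that meets $Y$ either starts in $R^-\setminus X$ or uses an edge leaving $X$. Thus, by~\eqref{eq:hubcut},
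\[
 \tfrac12\,\E\lambda(R^-,2^j)\le\E\mu(R^-\setminus X)+2\mu(R)/C .
\]
A vertex that lies in $X$ with probability $t$ lies in $R^-\setminus X$ with probability $t^k(1-t)\le1/k$. Since $R_{j-1}\subseteq R^-$, we obtain $\E\lambda(R_{j-1},2^j)\le4\mu(R)/k$. The sum over all internal nodes is at most $4\ell\mu(V)/k\le\eps\mu(V)$. The remaining term $\lambda(R_{J-1},2^J)$ is zero because $2^J>n$.
\end{proof}

\subsection{Putting Things Together}

The next theorem says that each input cut is either close to a cheap cut or crossed by much of the demand.

\begin{theorem}\label{thm:cuts}
Using $O(\log n)$ fair pairs and $\wt O(m)$ further time, one can compute $\chi^1,\dots,\chi^d\in\{\pm1\}^V$ and a succinct $\mu$-bounded demand matrix $D$ of congestion $O(\sqrt{\log n})$ such that, for every $a$,
\[
 c[\chi^a]\le4\mu(V)
 \qquad\text{and}\qquad
 \E\,\mu(\{p:\chi^a_p\ne s^a_p\})\le12\,\E D[s^a]+26\eps\mu(V).
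\]
\end{theorem}

\begin{proof}
\emph{The flows.}
Apply Lemma~\ref{lem:hubs} and delete the edges between different parts. For each $a$, compute a $2$-fair pair with supply $\mu_p$ where $s^a_p=1$ and sink capacity $\mu_p$ where $s^a_p=-1$. Let $F_a\le\mu(V)/2$ be the flow value. Let $\chi^a$ be $1$ on the source side and $-1$ elsewhere. The cut has capacity at most $2F_a$. Hence $\mu(\{\chi^a\ne s^a\})\le2F_a$, and $c[\chi^a]\le4\mu(V)$ once the deleted edges are counted.

Decompose the flow, and in each $R_j$ discard the paths with at least $2^{j+1}$ vertices. Let $f^a$ be the remaining flow on $G$. By Lemma~\ref{lem:hubs}(5),
\begin{equation}\label{eq:disagree}
 \E\,\mu(\{\chi^a\ne s^a\})\le2\,\E\val(f^a)+2\eps\mu(V).
\end{equation}

\emph{The demands.}
Condition on everything so far, and consider a part $R=R_j$ with $\mu(R)>0$. For a hub $h\in U_j$, let $\nu_h:=\sum_{p\in R}\Gamma_{ph}$. Ignore hubs with $\nu_h=0$. For the others, let $\rho_h$ be the probability vector on $R$ with entries $\Gamma_{ph}/\nu_h$.

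Apply Lemma~\ref{lem:merge} to the flows $f^a$ restricted to $R$, and draw $M:=\lceil|U_j|/\eps^2\rceil$ independent pairs $(P,Q)$. For each pair, independently draw a hub $h$ with probability $\Gamma_{Ph}/\mu_P$ and a hub $h'$ with probability $\Gamma_{Qh'}/\mu_Q$. Add $\mu(R)/M$ to the entry $(h,h')$ of an initially zero matrix $\wh N$. The restricted flows have $\ell_1$-norm at most $2^{j+1}\mu(R)$, so a sample takes $\wt O(2^j)$ time. By Lemma~\ref{lem:hubs}(4), the expected sampling time over all parts is $\wt O(n)$.

The sum of row $h$ of $\wh N$ has mean $\nu_h$ and variance at most $\mu(R)\nu_h/M$. So the expected total deviation of the row sums from $\nu$ is at most
\[
 \sum_h\sqrt{\mu(R)\nu_h/M}\le\mu(R)\sqrt{|U_j|/M}\le\eps\mu(R).
\]
The same holds for the columns. Scale down the rows, and then the columns, whose sums exceed $\nu_h$. This gives a $\nu$-bounded matrix $N\le\wh N$ and removes at most $2\eps\mu(R)$ weight in expectation. Define
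\[
 D_R:=\frac12\sum_{h,h'}N_{hh'}\,\rho_h\rho_{h'}^\top+\frac12\sum_h\nu_h\,\rho_h\rho_h^\top,
 \qquad D:=\sum_RD_R .
\]
The matrix $D$ is $\mu$-bounded. Each $D_R$ is a product of three sparse matrices, so $D$ is succinct.

\emph{The analysis.}
Fix $z\in\R^V$. For one sample $(P,Q,h,h')$, draw $P'\sim\rho_h$ and $Q'\sim\rho_{h'}$ independently, and put
\[
 A:=\mu(R)\,\E|z_P-z_Q|,\qquad A':=\mu(R)\,\E|z_{P'}-z_{Q'}|,\qquad
 I:=\sum_h\nu_h\,(\rho_h\rho_h^\top)[z].
\]
Given $h$, the vertices $P$ and $P'$ are independent with distribution $\rho_h$. Thus $\mu(R)\E|z_P-z_{P'}|=I$, and likewise for $Q$ and $Q'$. It follows that $|A-A'|\le2I$. The triangle inequality through $h$ also gives $I\le2\sum_{p\in R}\sum_h\Gamma_{ph}|z_p-z_h|$.

We have $\E D_R[z]\le(A'+I)/2\le(A+3I)/2$. Summing over the parts and using Lemmas~\ref{lem:merge}(1) and~\ref{lem:hubs}(3), we see that $D$ has congestion $O(\sqrt d+\ell^4)=O(\sqrt{\log n})$.

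For $z=s^a$ all differences are at most $2$, so Lemma~\ref{lem:merge}(2) gives
\[
 \E D_R[s^a]\ge\frac{A'+I}2-2\eps\mu(R)\ge\frac A4-2\eps\mu(R)\ge\frac{\val(f^a|_R)}6-2\eps\mu(R).
\]
Summing over the parts and substituting into~\eqref{eq:disagree} proves the theorem.
\end{proof}

\section{Approximating Bipartiteness Ratio and Sparsest Cut}

We first build an oracle for MMWU. Its input is a graph $G=(V,E)$ with capacities $c$ and vertex weights $b\ge1$, together with vectors $v_p$ of dimension $O(\log n)$. Write $B:=b(V)$ and $\omega_p:=\norm{v_p}^2$. We assume that $\sum_pb_p\omega_p=1$.

\subsection{Smoothing the Vector Lengths}

The next lemma approximates $\omega$ by a function of small variation, unless it can route demands from long vectors to shorter ones.

\begin{lemma}\label{lem:smooth}
Fix $\eps\in(0,1/2]$. Using $O(\log B)$ fair pairs and $\wt O(m)$ further time, one can compute $u\in\R_{\ge0}^V$ and a succinct $b$-bounded demand matrix $D^0$ of congestion $1$ such that
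\begin{enumerate}[(1)]
\item if $u_p>u_q$, then $u_p\ge(1+\eps)u_q$;
\item $c[u]\le2$ and $\sum_pb_pu_p\le2$;
\item $\sum_pb_p|u_p-\omega_p|\le6\eps+64\eps^{-3}\cE_{D^0}(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_0:=0$ and $t_k:=(\eps/B)(1+\eps)^{k-1}$ for $k\ge1$. Let $L=O(\log B)$ be the first index with $t_L\ge1$, and let $\alpha:=1+1/L$. We construct sets $V=X_0\supseteq X_1\supseteq\dots\supseteq X_L$. In step $k$, merge $V\setminus X_{k-1}$ into the sink. Give $p\in X_{k-1}$ supply $b_p$ if $\omega_p\ge(1+\eps)t_k$, and sink capacity $b_p/\eps$ if $\omega_p<t_k$. Let $(X_k,f_k)$ be an $\alpha$-fair pair, and view $f_k$ as a flow on $G$. Define
\[
 u:=\sum_{k=1}^L(t_k-t_{k-1})\one_{X_k}.
\]
Its values are among the $t_k$, so (1) holds. Comparing the $k$th cut with the total supply gives
\[
 c[\one_{X_k}]+\eps^{-1}b(X_k\cap\{\omega<t_k\})\le2\,b(\{\omega\ge t_k\}).
\]
Multiply by $t_k-t_{k-1}$ and sum over $k$. This gives $c[u]+\eps^{-1}\sum_pb_p(u_p-\omega_p)_+\le2$, which implies (2).

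Call $X_{k-1}\setminus X_k$ \emph{layer $k$}. A vertex $p$ in this layer has $u_p=t_{k-1}$, and we call it \emph{stranded} if $\omega_p\ge(1+\eps)t_k$. If it is not stranded, then $\omega_p\le2\eps/B$ when $k=1$, and $\omega_p-u_p\le2\eps\omega_p$ when $k\ge2$. Vertices of $X_L$ have $u_p\ge1\ge\omega_p$. Therefore
\begin{equation}\label{eq:stranded}
 \sum_pb_p|u_p-\omega_p|\le6\eps+\sum_{p\text{ stranded}}b_p\omega_p .
\end{equation}

We glue the flows into one feasible flow $f$. It is zero on the edges touching $X_L$. On any other edge it equals $\alpha^{-k}f_k$, where $k$ is the higher of the layers of the two endpoints. No flow of $f_k$ leaves the sink, so $f$ never moves to a higher layer.

Let $p$ be in layer $k$. For an edge $qp$ with $q\in X_k$, fairness gives $f(q,p)\le\alpha^{-k-1}c_{qp}\le\alpha^{-k}f_k(q,p)$. On the other edges at $p$ we have $f=\alpha^{-k}f_k$. Hence
\[
 \dv f(p)\ge\alpha^{-k}\dv f_k(p).
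\]
If $p$ is stranded, then its source edge is in the $k$th cut, so $\dv f(p)\ge\alpha^{-k-1}b_p\ge b_p/4$. If $\dv f(p)<0$, then $\omega_p<t_k$ and $|\dv f(p)|\le b_p/\eps$.

Decompose $\eps f$ into paths. From each stranded $p$, keep paths of total value exactly $\eps b_p/4$, and let $D^0$ record their endpoints. This matrix is sparse and $b$-bounded, and it has congestion $1$. A kept path from $p$ in layer $k$ ends at a vertex $q$ with $\omega_q<t_k\le\omega_p/(1+\eps)$. Thus
\[
 \norm{v_p-v_q}^2\ge\bigl(1-(1+\eps)^{-1/2}\bigr)^2\omega_p\ge\eps^2\omega_p/16 .
\]
So the last sum in~\eqref{eq:stranded} is at most $64\eps^{-3}\cE_{D^0}(v)$.
\end{proof}

\subsection{The Oracle}

\begin{theorem}\label{thm:oracle}
There are absolute constants $C_0>0$ and $\gamma\in(0,1/64]$ with the following property. Given $\tau>0$, and using $O(\log(nB))$ fair pairs and $\wt O(m)$ further time, one can compute
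\begin{itemize}
\item a succinct $b$-bounded demand matrix $D$ of congestion $K=O(\sqrt{\log n})$, and
\item $d=O(\log n)$ functions $\varphi^a:V\to[-\tau,\tau]$ with $c[\varphi^a]\le C_0$.
\end{itemize}
Moreover, let $\Pi$ be any $b$-bounded demand matrix on the vertices $\{p:\omega_p\le\tau\}$ with $\cE_\Pi(v)\ge1$. Then
\[
 \E\,\cE_D(v)\ge4\gamma
 \qquad\text{or}\qquad
 \Pr\bigl(\max_a\Pi[\varphi^a]\ge1/16\bigr)\ge\gamma .
\]
\end{theorem}

\begin{proof}
\emph{Construction.}
Let $\eps$ be a small constant, to be chosen below, and obtain $u$ and $D^0$ from Lemma~\ref{lem:smooth}. Write $v_p=\sqrt{\omega_p}\,\wh v_p$ with unit vectors $\wh v_p$, and let $\angle_{pq}$ be the angle between $\wh v_p$ and $\wh v_q$. Cut these unit vectors by $d=O(\eps^{-2}\log n)$ independent random hyperplanes through the origin, obtaining $s^1,\dots,s^d\in\{\pm1\}^V$. Let $\ham_{pq}$ be the fraction of the cuts that separate $p$ and $q$. Its mean is $\angle_{pq}/\pi$~\cite{GW95}. By Hoeffding's inequality and a union bound,
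\begin{equation}\label{eq:hash}
 \E\max_{p,q}\,(\ham_{pq}-\angle_{pq}/\pi)_+\le\eps .
\end{equation}

Set $\mu_p:=b_pu_p$, so that $\mu(V)\le2$. Set $c'_{pq}:=c_{pq}u_p$ if $u_p=u_q$, and $c'_{pq}:=0$ otherwise. Apply Theorem~\ref{thm:cuts} to $c'$, $\mu$, and the cuts $s^a$, obtaining $\chi^a$ and $D'$. Since $c'[u]=0$ and $D'$ is $\mu$-bounded, almost surely $D'_{pq}>0$ implies $u_p=u_q>0$. Let $D^1_{pq}:=D'_{pq}/u_p$ on these pairs and zero elsewhere. We output
\[
 D:=\tfrac12(D^0+D^1),\qquad\varphi^a_p:=\min\{u_p,\tau\}\,\chi^a_p .
\]

The matrix $D$ is succinct and $b$-bounded. For $z\in\R^V$, let $z'_p:=z_p/u_p$, with $z'_p:=0$ when $u_p=0$. Then $D^1[z]=D'[z']$ and $c'[z']\le c[z]$, which gives the congestion bound. Truncation does not increase differences, so Lemma~\ref{lem:smooth}(1) and (2) give
\[
 c[\varphi^a]\le c'[\chi^a]+\sum_{pq\in E:\,u_p\ne u_q}c_{pq}(u_p+u_q)\le8+\frac3\eps c[u]\le8+\frac6\eps=:C_0 .
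\]

\emph{The alternative.}
Put $\gamma:=\eps^4/4$, and suppose that $\E\,\cE_D(v)<\eps^4$. In the rest of the proof, implied constants do not depend on $\eps$. By Lemma~\ref{lem:smooth}(3), the quantity $\Delta:=\sum_pb_p|u_p-\omega_p|$ has expectation $O(\eps)$.

The vectors $v'_p:=\sqrt{u_p}\,\wh v_p$ satisfy $\sum_pb_p\norm{v'_p-v_p}^2\le\Delta$. Therefore
\[
 \cE_{D'}(\wh v)=\cE_{D^1}(v')\le3\cE_{D^1}(v)+6\Delta,
\]
and this also has expectation $O(\eps)$. We have $2\angle_{pq}/\pi\le\norm{\wh v_p-\wh v_q}$, and $D'$ has total weight at most $2$. So \eqref{eq:hash} and the Cauchy--Schwarz inequality give
\[
 \E\,\frac1d\sum_aD'[s^a]=2\,\E\sum_{p,q}D'_{pq}\ham_{pq}\le\sqrt{2\,\E\,\cE_{D'}(\wh v)}+4\eps=O(\sqrt\eps).
\]
By Theorem~\ref{thm:cuts}, the average over $a$ of $\E\,\mu(\{\chi^a\ne s^a\})$ is then $O(\sqrt\eps)$. If $\omega_p\le\tau$, then $|\varphi^a_p-\omega_ps^a_p|\le|u_p-\omega_p|+2u_p\one[\chi^a_p\ne s^a_p]$. Since $\Pi$ is $b$-bounded and involves only such vertices,
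\begin{equation}\label{eq:close}
 \E\,\frac1d\sum_a\Pi[\varphi^a]\ge\E\,\frac1d\sum_a\Pi[\omega s^a]-O(\sqrt\eps),
\end{equation}
where $\omega s^a$ is the entrywise product.

For $\omega_p\ge\omega_q$, we have $\E|\omega_ps^a_p-\omega_qs^a_q|=\omega_p-\omega_q+2\omega_q\angle_{pq}/\pi$, whereas
\[
 \norm{v_p-v_q}^2\le2(\sqrt{\omega_p}-\sqrt{\omega_q})^2+2\omega_q\norm{\wh v_p-\wh v_q}^2\le2(\omega_p-\omega_q)+4\omega_q\angle_{pq}.
\]
Thus $\E\,\Pi[\omega s^a]\ge\cE_\Pi(v)/(2\pi)\ge1/(2\pi)$. Choose $\eps$ so small that the right side of~\eqref{eq:close} is at least $1/8$. We always have $\Pi[\varphi^a]\le2\mu(V)\le4$. Hence $\max_a\Pi[\varphi^a]\ge1/16$ with probability at least $1/64\ge\gamma$.
\end{proof}

\subsection{The Game via Matrix Multiplicative Weight Update}

We treat two settings together. Each consists of a subspace $\cZ\subseteq\R^V$, with the Euclidean norm $\norm\cdot_b$, and a $b$-bounded demand matrix $\Pi$.
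\begin{itemize}
\item \emph{Signed setting.} The vertices come in pairs $\{p,\bar p\}$ with $b_p=b_{\bar p}$. Let $\cZ:=\{z:z_{\bar p}=-z_p\text{ for all }p\}$ and $\Pi_{p\bar p}:=b_p$. The other entries of $\Pi$ are zero.
\item \emph{Unsigned setting.} Let $\cZ:=\{z:\sum_pb_pz_p=0\}$ and $\Pi_{pq}:=b_pb_q/B$.
\end{itemize}

\begin{theorem}\label{thm:game}
In either setting, let $\theta\in[1/(2B),1]$ be given. Let $z\in\cZ\cap[-1,1]^V$ be an unknown vector with $\norm z_b^2\ge\theta B$. Within the bounds of Theorem~\ref{thm:main}, one can find with high probability a set $S$ such that
\[
 \Pi[\one_S]=\Omega(\theta B)
 \qquad\text{and}\qquad
 \frac{w[\one_S]}{\Pi[\one_S]}\le O(\sqrt{\log n})\cdot\frac{w[z]}{\norm z_b^2}.
\]
\end{theorem}

Let $\delta:=\gamma/100$ and $\tau:=1/(\delta\theta B)$, and let $T$ be a large constant times $\log n$. Algorithm~\ref{alg:game} tests a guess $r>0$. Round $t$ produces a quadratic form $q_t$ with $0\le q_t(y)\le\norm y_b^2$. Let $\BF_t$ be the operator on $\cZ$ that represents $q_t$, and let $\BX_t$ be as in Lemma~\ref{lem:mmwu}. For vectors $v=(v_p)$, we write $q_t(v)$ for the sum of $q_t$ over the coordinate functions of $v$.

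\begin{algorithm}[t]
\caption{The game for a guess $r$}\label{alg:game}
\For{$t=1$ \KwTo $T$}{
 Compute vectors $v=v^{(t)}$ from $\BX_t$ by Lemma~\ref{lem:sketch}, and let $H\gets\{p:\norm{v_p}^2>\tau\}$\;
 \eIf{$\sum_{p\in H}b_p\norm{v_p}^2>1/4$}{
  $q_t(y)\gets\sum_{p\in H}b_py_p^2$\;
 }{
  Run Theorem~\ref{thm:oracle} with $c=w/r$ to obtain $D$ and $\varphi^1,\dots,\varphi^d$\;
  Record any $\varphi^a$ with $\Pi[\varphi^a]\ge1/16$\;
  $q_t(y)\gets\cE_D(y)/4$\;
 }
}
\Return a recorded function, or \textbf{fail} if there is none\;
\end{algorithm}

We compute the vectors by the sketching method of~\cite{AK16}.

\begin{lemma}\label{lem:sketch}
In round $t$, one can compute in $\wt O(m)$ time vectors $v_p$ of dimension $O(\log n)$, with coordinate functions in $\cZ$ and $\sum_pb_p\norm{v_p}^2=1$. With high probability, every possible choice of $q_t$ satisfies $q_t(v)\le16\tr(\BF_t\BX_t)+\delta$.
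\end{lemma}

\begin{proof}
Let $\BY:=\exp(-\frac14\sum_{t'<t}\BF_{t'})$, so that $\BX_t=\BY^2/\tr\BY^2$. Let $y^i:=\BY\xi^i$ for $O(\log n)$ independent standard Gaussian vectors $\xi^i\in\cZ$. Consider the $O(n^2)$ linear functionals $y\mapsto y_p$ and $y\mapsto y_p-y_q$. By the chi-squared tail bound, with high probability the empirical mean square of each is within a factor of two of its expectation. Both $q_t$ and $\norm\cdot_b^2$ are nonnegative combinations of these squares. Hence
\[
 \sum_iq_t(y^i)\le4\tr(\BF_t\BX_t)\sum_i\norm{y^i}_b^2 .
\]
The exponent in $\BY$ has norm at most $T/4$. A Taylor polynomial of degree $O(T)$ therefore gives $\wt y^i\in\cZ$ with $\norm{\wt y^i-y^i}_b^2\le(\delta/4)\norm{y^i}_b^2$. This takes $\wt O(m)$ time, since the demand matrices are succinct and projection onto $\cZ$ takes linear time. Now $q_t(\wt y^i)\le2q_t(y^i)+(\delta/2)\norm{y^i}_b^2$ and $\norm{\wt y^i}_b^2\ge\norm{y^i}_b^2/2$. Take the $\wt y^i$, scaled by a common normalizing factor, as the coordinate functions of $v$.
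\end{proof}

\begin{lemma}\label{lem:success}
If $r\ge Kw[z]/(\delta\norm z_b^2)$, then Algorithm~\ref{alg:game} returns a function with high probability.
\end{lemma}

\begin{proof}
Consider a round that calls the oracle, so that $h:=\sum_{p\in H}b_p\omega_p\le1/4$. Let $\Pi'$ be the restriction of $\Pi$ to $V\setminus H$. In the signed setting, $\cE_{\Pi'}(v)=4(1-h)\ge1$. In the unsigned setting, put $\kappa:=b(H)/B\le1/(\tau B)\le\delta$. By $\sum_pb_pv_p=0$ and the Cauchy--Schwarz inequality,
\[
 \cE_{\Pi'}(v)=2(1-\kappa)(1-h)-\frac2B\Bigl\lVert\sum_{p\in H}b_pv_p\Bigr\rVert^2\ge2(1-\kappa-h)\ge1 .
\]
So Theorem~\ref{thm:oracle} applies to $\Pi'\le\Pi$. Let $I_t$ indicate that round $t$ records a function. We claim that, conditioned on the earlier rounds,
\[
 \E\bigl[q_t(v^{(t)})+I_t\bigr]\ge\gamma
 \qquad\text{and}\qquad
 \E\,q_t(z)\le\delta\norm z_b^2 .
\]
If the oracle is called, the first bound is Theorem~\ref{thm:oracle}, and the second follows from $\cE_D(z)\le2D[z]$ and the congestion bound. Otherwise $q_t(v^{(t)})>1/4$ and $q_t(z)\le b(H)\le1/\tau\le\delta\norm z_b^2$.

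The variables $q_t(v^{(t)})$, $I_t$, and $q_t(z)/\norm z_b^2$ lie in $[0,1]$. By Azuma's inequality, with high probability,
\[
 \sum_t\bigl(q_t(v^{(t)})+I_t\bigr)\ge99\delta T
 \qquad\text{and}\qquad
 \lambda_{\min}\Bigl(\sum_t\BF_t\Bigr)\le\sum_t\frac{q_t(z)}{\norm z_b^2}\le2\delta T .
\]
For $T\ge4\delta^{-1}\ln n$, Lemma~\ref{lem:mmwu} gives $\sum_t\tr(\BF_t\BX_t)\le5\delta T$. Lemma~\ref{lem:sketch} then gives $\sum_tq_t(v^{(t)})\le81\delta T$. Thus some $I_t$ equals one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Suppose that the guess $r$ returns $\varphi$, and let $S_t:=\{p:\varphi_p>t\}$. Then
\[
 \int_{-\tau}^{\tau}w[\one_{S_t}]\,dt=w[\varphi]\le C_0r,
 \qquad
 \int_{-\tau}^{\tau}\Pi[\one_{S_t}]\,dt=\Pi[\varphi]\ge\frac1{16}.
\]
The thresholds with $\Pi[\one_{S_t}]<1/(64\tau)$ contribute at most $1/32$ to the second integral. A sweep over the other thresholds thus finds $S$ with
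\[
 \Pi[\one_S]\ge\delta\theta B/64
 \qquad\text{and}\qquad
 w[\one_S]\le32C_0r\,\Pi[\one_S].
\]

Use binary search over powers of two, from just below $1/(32C_0B)$ to just above $4Kw(E)/\delta$. This takes $O(\log\log W)$ guesses, and with high probability Lemma~\ref{lem:success} holds for all of them. The largest guess succeeds, because $w[z]\le2w(E)$ and $\norm z_b^2\ge1/2$. If the smallest guess succeeds, then $w[\one_S]<1$, so $w[\one_S]=0$. Otherwise we find a successful $r$ such that $r/2$ fails. Then $r<2Kw[z]/(\delta\norm z_b^2)$, as required.

Each guess takes $O(\log n)$ rounds. Each round uses $O(\log B)$ fair pairs, since $B\ge n$, and $\wt O(m)$ further time. Every fairness parameter is $1+\Omega(1/\log B)$. If $W\le\poly(n)$, the positive capacities in every network have ratio $\poly(n)$, so Theorem~\ref{thm:fair} gives total time $\wt O(m)$.
\end{proof}

\subsection{Proofs of the Main Theorems}

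\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G'$ be the auxiliary graph of~\cite{ACMM05,SYY25}. Each $i\in V$ gives two vertices $i^+,i^-$ of weight $b_i$. Each $ij\in E$ gives two edges $i^+j^-$ and $i^-j^+$ of weight $w_{ij}$. We use the signed setting on $G'$, with the pairs $\{i^+,i^-\}$.

A vector $x^*\in\{0,\pm1\}^V$ gives $z\in\cZ$ by $z_{i^\pm}:=\pm x^*_i$, and
\begin{equation}\label{eq:lift}
 w[z]=2\sum_{ij\in E}w_{ij}|x^*_i+x^*_j|,\qquad\norm z_b^2=2\sum_ib_i|x^*_i| .
\end{equation}
Conversely, a vertex set $S$ of $G'$ gives $x_i:=\one_S(i^+)-\one_S(i^-)\in\{0,\pm1\}$. Since $x_i+x_j=(\one_S(i^+)-\one_S(j^-))+(\one_S(j^+)-\one_S(i^-))$, we have
\begin{equation}\label{eq:project}
 \sum_{ij\in E}w_{ij}|x_i+x_j|\le w[\one_S],\qquad2\sum_ib_i|x_i|=\Pi[\one_S].
\end{equation}
Take $x^*$ optimal and apply Theorem~\ref{thm:game} with the smallest allowed $\theta$. The resulting $x$ is nonzero and satisfies $\beta_b(x)\le O(\sqrt{\log n})\,\beta_b(G)$.
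\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparsest}]
Use the unsigned setting on $G$. For an optimal cut $S^*$, let $z:=\one_{S^*}-b(S^*)/B$. Then $w[z]=w[\one_{S^*}]$ and $\norm z_b^2\ge\frac12\min\{b(S^*),b(\ol{S^*})\}$. Also, $\Pi[\one_S]\le2\min\{b(S),b(\ol S)\}$ for every $S$. Apply Theorem~\ref{thm:game} with $\theta=1/(2B)$ for sparsest cut, and with $\theta=\kappa/2$ for balanced separator.
\end{proof}

\section{Application to Minimum Uncut}

For $U\subseteq V$, let $\OPT(U)$ be the minimum uncut weight of $G[U]$. We first show how to fix the sides of a constant fraction of the vertex weight.

\begin{lemma}\label{lem:partial}
There are a constant $c_1>0$ and a factor $A=O(\sqrt{\log n})$ with the following property. Given $U\subseteq V$ and polynomially bounded weights $w,b$, one can find in $\wt O(m)$ time, with high probability, a vector $x\in\{0,\pm1\}^U$ such that
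\[
 \sum_{i\in U}b_i|x_i|\ge c_1b(U)
 \qquad\text{and}\qquad
 \sum_{ij\in E(U)}w_{ij}|x_i+x_j|\le A\cdot\OPT(U).
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:game} with $\theta=1$ to the auxiliary graph of $G[U]$. We keep the original $n$ in all parameters, so the failure probability is $1/\poly(n)$. By~\eqref{eq:lift}, an optimal bipartition of $U$ gives $z$ with $w[z]=4\OPT(U)$ and $\norm z_b^2=2b(U)$. The claim follows from~\eqref{eq:project} and $\Pi[\one_S]\le2b(U)$.
\end{proof}

Algorithm~\ref{alg:uncut} peels the graph with this lemma. It then raises the weights of the vertices that survived for a long time, and starts again.

\begin{algorithm}[t]
\caption{Reweighted peeling for minimum uncut}\label{alg:uncut}
Let $\rho$ be the uniform probability vector on $V$\;
\For{$t=1$ \KwTo $T:=\lceil\ln n\rceil$}{
 Set $b_i\gets\lceil n\rho_i\rceil$ for all $i$, and $V_0\gets V$\;
 \For{$k=0,1,\dots$ as long as $V_k\ne\emptyset$}{
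  Apply Lemma~\ref{lem:partial} to $V_k$ to obtain $x$\;
  Put each $i$ with $x_i\ne0$ on side $x_i$ of the $t$th bipartition, and set $\dep_t(i)\gets k+1$\;
  $V_{k+1}\gets\{i\in V_k:x_i=0\}$\;
 }
 Set $\rho_i\gets\rho_i\exp(c_1\dep_t(i)/2)/Z_t$ for all $i$, where $Z_t$ normalizes the sum to one\;
}
\Return the best of the $T$ bipartitions\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:uncut}]
Fix a round $t$. Since $b(V)\le2n$, we have $b(V_k)\le2ne^{-c_1k}$. So the inner loop has $O(\log n)$ iterations, and the total time is $\wt O(m)$. Moreover, $\rho(V_k)\le b(V_k)/n\le2e^{-c_1k}$, and therefore
\[
 Z_t\le\sum_{k\ge0}2e^{-c_1k}e^{c_1(k+1)/2}=:Z=O(1).
\]
Each $\rho_i$ starts at $1/n$ and ends at most $1$. Taking logarithms gives, for every vertex $i$,
\begin{equation}\label{eq:depth}
 \frac1T\sum_t\dep_t(i)\le\frac2{c_1}\Bigl(\frac{\ln n}T+\ln Z\Bigr)=O(1).
\end{equation}

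Suppose that the $t$th bipartition leaves an edge $ij$ uncut. Then $|x_i+x_j|\ge1$ in the first iteration that places $i$ or $j$. Let $E^*$ be the set of uncut edges of an optimal solution. The uncut weight in round $t$ is at most
\[
 A\sum_k\OPT(V_k)\le A\sum_kw(E^*\cap E(V_k))=A\sum_{ij\in E^*}w_{ij}\min\{\dep_t(i),\dep_t(j)\}.
\]
By~\eqref{eq:depth}, the average of this bound over $t$ is $O(A)\cdot\OPT(V)$.
\end{proof}

In polynomial time, any $\alpha$-approximation for $\beta_b$ gives the conclusion of Lemma~\ref{lem:partial} with $c_1=1/2$ and $A=8\alpha$. Indeed, remove the supports of approximate solutions until half of $b(U)$ is gone. Each solution has ratio at most $4\alpha\OPT(U)/b(U)$, and combining them at most doubles their total cost. Algorithm~\ref{alg:uncut} then gives an $O(\alpha)$-approximation for minimum uncut, as claimed in the introduction.

\section{Directed Bipartiteness Ratio}

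Let $G$ be a directed graph with weighted in-degrees $d_{\rm in}$ and out-degrees $d_{\rm out}$. Build an undirected graph on the copies $i^+,i^-$ of its vertices, each of weight $b_i$, and a sink. Each arc $(i,j)$ gives an edge $i^+j^-$ of capacity $w_{ij}$. Join $i^+$ to the sink with capacity $d_{\rm in}(i)$, and join $i^-$ to the sink with capacity $d_{\rm out}(i)$. For a set $X$ of copies, let $\partial(X)$ be the capacity of its boundary.

\begin{lemma}\label{lem:directed}
Let $\varrho:=\min_{X\ne\emptyset}\partial(X)/b(X)$. Then $\varrho\le\beta_b(G)$. Conversely, from any nonempty $X$ one can compute in linear time a nonzero $x\in\{0,\pm1\}^V$ with $\beta_b(x)\le2\partial(X)/b(X)$.
\end{lemma}

\begin{proof}
A vector $x\in\{0,\pm1\}^V$ corresponds to $X=\{i^+:x_i=1\}\cup\{i^-:x_i=-1\}$. For each of the nine values of $(x_i,x_j)$,
\[
 \psi_{ij}(x)=|\one_X(i^+)-\one_X(j^-)|+\one_X(i^-)+\one_X(j^+).
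\]
Hence $\beta_b(x)=\partial(X)/b(X)$, which proves the first claim.

Now suppose that a set $X$ contains both copies of $i$. Removing $i^-$ changes $\partial(X)$ by at most $d_{\rm in}(i)-d_{\rm out}(i)$. Removing $i^+$ instead changes it by at most $d_{\rm out}(i)-d_{\rm in}(i)$. Remove a copy whose bound is nonpositive. After doing so for every such $i$, the set corresponds to a vector $x$. Its boundary has not grown, and it keeps at least half of its weight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
Let $\alpha:=(1+\eps/2)^{1/3}$. For a guess $r$, give every copy $p$ supply $rb_p$, and compute an $\alpha$-fair pair with source side $X$. If $X\ne\emptyset$, then the flow leaving $X$ is between $\partial(X)/\alpha$ and $rb(X)$, so $\partial(X)/b(X)\le\alpha r$. If $X=\emptyset$, then every copy $p$ sends at least $rb_p/\alpha$ to the sink, so $\varrho\ge r/\alpha$.

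Guesses above $2\alpha w(E)$ give a nonempty set. A nonempty set for a guess below $1/(2\alpha b(V))$ has $\partial(X)=0$. Binary search over the powers of $\alpha$ in this range thus finds a nonempty $X$ with $\partial(X)/b(X)\le\alpha^3\varrho$. By Lemma~\ref{lem:directed} the ratio is $2\alpha^3=2+\eps$, and by Theorem~\ref{thm:fair} the time is $\wt O(m)$.
\end{proof}

\end{document}
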